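\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem*{question}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\cH}{\mathcal H}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Homeo}{\mathrm{Homeo}_0(\T^2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\asym}{asym}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\scl}{scl}

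\title{On the symmetry of sublinear diffusion and\\ quasimorphisms of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The shape of the sublinear diffusion of a pseudorotation of $\T^2$ is recorded by its generalized rotation sets. Einabadi showed that every centrally symmetric convex shape occurs. We prove that no other shape does. In fact, if the displacement set of one iterate of a homeomorphism is far from being centrally symmetric, then the rotation set has nonempty interior, and the threshold is an absolute constant. This follows from a law of composition for displacement sets, which also shows that the \textit{odd part of the support function} of the rotation set is a quasimorphism. We obtain in this way explicit formulas for infinitely many independent continuous quasimorphisms on $\Homeo$.
\end{abstract}

\tableofcontents

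\section{Introduction}

Let $\Homeo$ be the group of homeomorphisms of $\T^2=\R^2/\Z^2$ isotopic to the identity, and let $\cH$ be the group of their lifts to $\R^2$. The \textit{rotation set} $\rho(F)$ of $F\in\cH$ consists of the limits of the sequences
$$\frac{F^{n_i}(z_i)-z_i}{n_i},\qquad z_i\in\R^2,\quad n_i\to\infty.$$
Misiurewicz and Ziemian \cite{mz} proved that it is compact and convex. When it is a point, the homeomorphism is called a \textit{pseudorotation}.

The rotation set only detects motion at linear speed. If it is large, this loses little information. D\'avalos \cite{dav} proved the following dichotomy when $\rho(F)$ contains $(0,a)$ and $(0,b)$ with $a<0<b$: either the displacements to the right are bounded by a constant $M(F)$, or some orbit moves to the right at linear speed. He deduced that orbits stay at bounded distance from $n\rho(F)$ when $\rho(F)$ is a rational polygon with interior. This was extended to all rotation sets with interior in \cite{az,lct}; see \cite{st} for segments.

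For pseudorotations, on the other hand, the orbits may spread without bound in every direction \cite{kk,kt}. To describe this \textit{sublinear diffusion}, Guih\'eneuf and Militon \cite{gm} introduced the \textit{generalized rotation sets} of $F$. These are the Hausdorff limits of the sequences
$$\frac{F^{n_i}([0,1]^2)-z_i}{\diam F^{n_i}([0,1]^2)},\qquad z_i\in F^{n_i}([0,1]^2),$$
whose denominators tend to infinity. They are compact and convex. If $\rho(F)$ is not a point they are homothetic to $\rho(F)$, so the notion is only new for pseudorotations.

Einabadi \cite{ein} proved that there are smooth pseudorotations which have, up to homothety and translation, every centrally symmetric compact convex set with more than one point as a generalized rotation set. This leaves the following question, which to our knowledge was open.

\begin{question}
Can a generalized rotation set of a pseudorotation fail to be centrally symmetric? For example, can it be a triangle?
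\end{question}

Every rational triangle is an ordinary rotation set \cite{kw}, so one might expect a positive answer. The answer is negative.

\begin{thmA}
Every generalized rotation set of a pseudorotation of $\T^2$ is centrally symmetric.
\end{thmA}

Together with Einabadi's theorem this completes the classification. Up to homothety and translation, \textit{the generalized rotation sets of pseudorotations are exactly the centrally symmetric compact convex sets with more than one point}.

The symmetry is already present, with a bounded error, before any rescaling. Define the \textit{displacement set} of $F$, and the \textit{asymmetry} of a compact convex set $K$, by
$$\Delta(F)=\conv\{F(z)-z\,:\,z\in\R^2\},\qquad \asym(K)=\min_{e\in\R^2}d_H(K,\,e-K),$$
where $d_H$ is the Hausdorff distance. Sums of sets are Minkowski sums, and $K-K'$ means $K+(-K')$. In all the statements below $C$ is one absolute constant, which we have not tried to optimize.

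\begin{thmB}
For every $F\in\cH$ and every $n\geq1$,
$$\asym\big(\Delta(F^n)-n\rho(F)\big)\leq C.$$
Consequently, one of the following holds:
\begin{itemize}
\item $\asym\Delta(F^n)\leq C$ for all $n\geq1$;
\item $\rho(F)$ is not centrally symmetric, and in particular it has nonempty interior.
\end{itemize}
\end{thmB}

As in the dichotomy of \cite{dav}, a single large deviation forces linear speed. Here nothing is assumed on the dynamics, and the threshold does not depend on $F$. For instance, if $\Delta(F)$ is close to a large equilateral triangle then $\rho(F)$ has interior, and the entropy is positive by \cite{lm}.

Our second subject is the group $\Homeo$. A \textit{quasimorphism} is a real function $q$ on a group whose \textit{defect} $\sup|q(gf)-q(g)-q(f)|$ is finite. It is \textit{homogeneous} if $q(f^n)=nq(f)$ for all $n\in\Z$. Poincar\'e's translation number is the basic example. Bowden, Hensel and Webb \cite{bhw} proved that $\Homeo$ carries infinitely many independent homogeneous quasimorphisms, answering a question from \cite{bip}. They obtain them from the action on the fine curve graph, by the method of \cite{bf}. We show that one can also read quasimorphisms directly from the rotation set.

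Let $h_K(u)=\max_{z\in K}\ip uz$ be the support function of $K$, and let $o_K(u)=h_K(u)-h_K(-u)$. For $u,v\in\R^2$ and $f\in\Homeo$ with lift $F$, set
$$q_{u,v}(f)=o_{\rho(F)}(u)+o_{\rho(F)}(v)-o_{\rho(F)}(u+v).$$
This does not depend on the lift. It compares the size of a triangle circumscribed to $\rho(F)$ with the size of the circumscribed triangle with opposite normals.

\begin{thmC}
The following hold.
\begin{enumerate}
\item Each $q_{u,v}$ is a continuous homogeneous quasimorphism on $\Homeo$, with defect at most $4C(|u|+|v|+|u+v|)$. If $(u,v)$ is a basis of $\Z^2$, the defect is at most $16C$.
\item The $q_{u,v}$ span a space of infinite dimension, even after restriction to the smooth diffeomorphisms.
\item The stable commutator length satisfies $\scl(f)\geq\asym(\rho(F))/8C$.
\end{enumerate}
\end{thmC}

The rotation set was related to the fine curve graph in \cite{bhmmw}. The closest earlier work is that of Hensel and Le Roux \cite{hl}. They show that the endpoints of the axis of a loxodromic element determine its rotation set up to scale, and they deduce criteria for positive stable commutator length. The qualitative principle that an asymmetric rotation set forces $\scl>0$ should be credited to them. What Theorem C adds is a formula for the quasimorphisms, and uniform bounds.

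All three theorems are consequences of the following law of composition.

\begin{thmD}
There is $C>0$ such that for all $F,G\in\cH$,
$$\asym\big(\Delta(F)+\Delta(G)-\Delta(GF)\big)\leq C.$$
\end{thmD}

Thus a composition may cancel any amount of displacement, but what is cancelled is always symmetric, up to a bounded error.

The form of the dichotomy in Theorem B is taken from \cite{dav}, and two steps of our proof resemble arguments of that paper. There, a piece of a stable set is glued to a piece of an unstable set to form a wall. Periodicity provides copies of the wall everywhere, and an arc which is stretched vertically must cross them. A related argument in \cite{dav} prolongs a continuum by two rays to get a barrier which cannot be bypassed. We use similar devices (Lemmas \ref{lem.sparse} and \ref{lem.exchange}), with images and preimages of a square in place of unstable and stable sets. This removes the need for periodic orbits and Brouwer foliations. The plan of passing through the center of a tripod comes from hyperbolic geometry, but no curve graph is used.

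Section \ref{sec.prel} contains notation and some facts from plane topology. Theorems A, B and C are deduced from Theorem D in Section \ref{sec.abc}, and Theorem D is proved in Section \ref{sec.D}.

\section{Preliminaries}\label{sec.prel}

\subsection{Notations.}

We write $\pr_1,\pr_2$ for the coordinates of $\R^2$, $|\cdot|$ for the euclidean norm and $|\cdot|_\infty$ for the maximum norm. A \textbf{column} is a vertical line with integer abscissa. A \textbf{translate} of a set is a translate by an element of $\Z^2$, and it is \textbf{vertical} if this element has the form $(0,k)$. A \textbf{continuum} is a nonempty compact connected set.

If $\nu$ is a linear function and $Y$ is compact, we set $\ext_\nu(Y)=\max_Y\nu-\min_Y\nu$, and we abbreviate $\ext_1=\ext_{\pr_1}$. For $\lambda\in\R$ let $\nu_\lambda=\pr_2-\lambda\,\pr_1$. A set is \textbf{$L$-thin} if it lies in a straight strip of width $L$, of any direction.

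For a continuous function $\varphi$ on the unit circle, define the seminorm
$$\|\varphi\|=\min_{e\in\R^2}\ \max_{|u|=1}|\varphi(u)-\ip eu|.$$
It vanishes exactly on the linear functions. For compact convex sets we have
$$o_{K+K'}=o_K+o_{K'},\qquad o_{-K}=-o_K,\qquad \asym(K)=\|o_K\|.$$
Translating $K$ adds a linear function to $o_K$.

\subsection{The rotation set.}\label{sec.rot}

We use the following facts from \cite{mz}. For $F,H\in\cH$ and $n\in\Z$ one has $\rho(F^n)=n\rho(F)$ and $\rho(HFH^{-1})=\rho(F)$. For $A\in\mathrm{GL}(2,\Z)$ one has $\rho(AFA^{-1})=A\rho(F)$. The sets $\Delta(F^n)/n$ converge to $\rho(F)$ in the Hausdorff distance. Finally, every point of $\conv F([0,1]^2)$ is within distance $\sqrt2$ of $F([0,1]^2)$, which is why generalized rotation sets are convex.

\subsection{Some plane topology.}

The following facts are classical; see \cite{kur} for (T1)--(T3), \cite{ck} for (T4) and \cite{eps} for (T5).
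\begin{enumerate}[(T1)]
\item Two continua of a closed disc which join interlaced pairs of boundary points intersect. We also apply this to continua prolonged by rays, by intersecting them with a large rectangle.
\item If $Y$ is a continuum not contained in a closed set $E$, then each component of $Y\cap E$ meets $\partial E$. A continuum which meets both boundary lines of a closed strip has a subcontinuum in the strip which meets both lines.
\item If a compact subset of a compact convex set $K$ separates two points in $K$, then one of its components does.
\item (Ker\'ekj\'art\'o) Each component of the intersection of finitely many bounded Jordan domains of the plane is a Jordan domain.
\item Homotopic essential simple loops of $\T^2$ are related by an element of $\Homeo$. Two simple arcs crossing a closed annulus, homotopic with fixed endpoints, are related by a homeomorphism isotopic to the identity relative to the boundary.
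\end{enumerate}

\begin{lemma}\label{lem.band}
Let $a,b$ be continua with $\pr_1(a)\subset\pr_1(b)$. If $a$ meets at most $m$ vertical translates of $b$, then $\ext_{\nu_\lambda}(a)\leq\ext_{\nu_\lambda}(b)+m+1$ for every $\lambda$.
\end{lemma}
\begin{proof}
There are at least $\ext_{\nu_\lambda}(a)-\ext_{\nu_\lambda}(b)-1$ integers $k$ for which $\nu_\lambda(b+(0,k))$ lies in the interior of $\nu_\lambda(a)$. Prolong $a$ by an upward ray from a maximum of $\nu_\lambda$ and a downward ray from a minimum. These translates of $b$ avoid the two rays, so they meet $a$ by (T1).
\end{proof}

\begin{lemma}\label{lem.curve}
Let $\Phi_1,\dots,\Phi_r\in\cH$ and $c_1,\dots,c_r\in\R$. Let $W$ be the component of $\bigcap_i\{\pr_1\Phi_i>c_i\}$ which contains a right half-plane. Then $W=\{\pr_1\Theta>0\}$ for some $\Theta\in\cH$.
\end{lemma}
\begin{proof}
Project to the annulus $\R\times\T^1$ and add its right end, obtaining a plane. The sets $\{\pr_1\Phi_i>c_i\}$ become bounded Jordan domains. By (T4), $\partial W$ projects to an essential simple loop of the annulus.

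The set $\overline W+(1,0)$ is connected, contains a right half-plane, and lies in $\bigcap_i\{\pr_1\Phi_i>c_i\}$. Hence it lies in $W$. So the loop is disjoint from its horizontal translates, and it projects to a simple loop of $\T^2$ homotopic to a vertical circle. We conclude by (T5).
\end{proof}

\subsection{Frames and small sets.}\label{sec.frames}

We think of an element of $\cH$ as a system of coordinates on the plane, and call it a \textbf{frame}. For frames $\Phi,\Psi$ let
$$\Delta(\Phi,\Psi)=\conv\{\Psi(z)-\Phi(z)\,:\,z\in\R^2\}=\Delta(\Psi\Phi^{-1}),$$
and write $h_{\Phi,\Psi}$ and $o_{\Phi,\Psi}$ for the associated functions. Note that $o_{\Psi,\Phi}=-o_{\Phi,\Psi}$. The \textbf{defect} of three frames is
$$d(\Phi_1,\Phi_2,\Phi_3)=\|o_{\Phi_1,\Phi_2}+o_{\Phi_2,\Phi_3}+o_{\Phi_3,\Phi_1}\|.$$
It does not change if we permute the frames, if we compose all of them on the right with the same element of $\cH$, or if we compose one of them on the left with a translation of $\R^2$. For any fourth frame $\Theta$,
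\begin{equation}\label{eq.tetra}
d(\Phi_1,\Phi_2,\Phi_3)\leq d(\Phi_1,\Theta,\Phi_2)+d(\Phi_2,\Theta,\Phi_3)+d(\Phi_3,\Theta,\Phi_1).
\end{equation}
The quantity in Theorem D is $d(\Id,F,GF)$. So we have to prove that $d$ is bounded.

A set $Y$ is \textbf{$\Phi$-small} if $\Phi(Y)$ has diameter at most $1$ for $|\cdot|_\infty$. Since $\Phi$ commutes with $\Z^2$, we have the following.

\begin{lemma}\label{lem.hits}
If $\Phi(Y)$ and $\Phi(Y')$ have diameters at most $r$ and $r'$ for $|\cdot|_\infty$, then the set $\{v\in\Z^2:Y\cap(Y'+v)\neq\emptyset\}$ has diameter at most $r+r'$ for $|\cdot|_\infty$. If $Y$ is $\Phi$-small and $|v|_\infty\geq2$, then $Y\cap(Y+v)=\emptyset$.
\end{lemma}

Let $Z$ be a continuum and $e\in\Z^2\setminus\{0\}$. Let $S(Z,e)$ be the smallest closed strip parallel to $e$ which contains $Z$. By (T1), $Z$ separates the two ends of this strip. We denote by $U_e(Z)$ the component of $S(Z,e)\setminus Z$ which contains the end in the direction of $e$.

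\begin{lemma}\label{lem.nested}
If $Z$ is $\Phi$-small and $j\geq2$, then $U_e(Z+je)\subset U_e(Z)$.
\end{lemma}
\begin{proof}
The continuum $Z$ is disjoint from $Z+je$. From a point of $Z$ minimizing $\ip e\cdot$, the ray of direction $-e$ avoids $Z+je$. Hence $Z$ is disjoint from the connected set $U_e(Z+je)$, and the inclusion follows.
\end{proof}

\section{Theorems A, B and C.}\label{sec.abc}

\noindent\textbf{Theorem B.} Theorem D says that $\|o_{\Delta(GF)}-o_{\Delta(G)}-o_{\Delta(F)}\|\leq C$. By induction,
$$\|o_{\Delta(F^{nk})}-k\,o_{\Delta(F^n)}\|\leq(k-1)C.$$
Dividing by $k$ and letting $k\to\infty$, we get
\begin{equation}\label{eq.homog}
\|o_{\Delta(F^n)}-n\,o_{\rho(F)}\|\leq C,
\end{equation}
which is the first assertion. If $\rho(F)$ is centrally symmetric then $\|o_{\rho(F)}\|=0$, and $\asym\Delta(F^n)\leq C$ for all $n$. Points and segments are centrally symmetric, so the dichotomy follows.

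\medskip
\noindent\textbf{Theorem A.} Let $K$ be a generalized rotation set, given by a sequence $n_i$ with diameters $d_i\to\infty$. The sets $\conv F^{n_i}([0,1]^2)$ and $\Delta(F^{n_i})$ are at Hausdorff distance at most $\sqrt2$. As $K$ is convex, Theorem B gives
$$\asym(K)=\lim_i\frac{\asym\Delta(F^{n_i})}{d_i}=0.$$

\medskip
\noindent\textbf{Theorem C.} By Theorem D and by (\ref{eq.homog}) with $n=1$,
\begin{equation}\label{eq.qm}
\|o_{\rho(GF)}-o_{\rho(G)}-o_{\rho(F)}\|\leq4C.
\end{equation}
The functional $\varphi\mapsto\varphi(u)+\varphi(v)-\varphi(u+v)$, defined on positively homogeneous functions, vanishes on linear functions and is bounded by $(|u|+|v|+|u+v|)\|\varphi\|$. This gives the bound on the defect. Homogeneity follows from $\rho(F^n)=n\rho(F)$. By (\ref{eq.homog}), $q_{u,v}$ is the uniform limit of the continuous functions obtained by replacing $\rho(F)$ with $\Delta(F^n)/n$, so it is continuous.

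If $u,v$ are the rows of $A\in\mathrm{GL}(2,\Z)$, then $q_{u,v}(f)=q_{(1,0),(0,1)}(AfA^{-1})$. The defect is then at most $4C(2+\sqrt2)\leq16C$. This proves item 1.

For $j\geq1$ let $K_j$ be the triangle with vertices $(0,0)$, $(1,0)$, $(0,j)$. It is a rotation set by \cite{kw}. The function $o_{K_j}$ is not differentiable at $(j,1)$, while $o_{K_i}$ is differentiable there for $i\neq j$. So these functions are independent modulo linear functions. A continuous function annihilated by all the functionals above is linear. Hence the $q_{u,v}$ span a space of infinite dimension. They are continuous and the diffeomorphisms are dense, which gives item 2.

Finally, write a commutator as $(fgf^{-1})g^{-1}$. By (\ref{eq.qm}), its rotation set has asymmetry at most $4C$. The rotation set of a product of $k$ commutators then has asymmetry at most $4C(2k-1)$. If $f^n$ is such a product, we get $n\asym\rho(F)\leq8Ck$, and item 3 follows.

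\section{Proof of Theorem D.}\label{sec.D}

We first describe the argument. In Sections \ref{sec.block} and \ref{sec.trans} we introduce a notion of transversality and show that it bounds the defect. In Section \ref{sec.middle} we reduce the theorem to triples in a special position, and in Section \ref{sec.walls} we use this position to build walls. Transversality is then obtained in two cases, in Sections \ref{sec.short} and \ref{sec.long}.

\subsection{Idea of the proof.}

Consider three frames $\Phi,\Id,\Psi$. The function
$$h_{\Phi,\Id}(u)+h_{\Id,\Psi}(u)-h_{\Phi,\Psi}(u)\geq0$$
measures the displacement lost in the direction $u$ when the two changes of frame are composed. We need its odd part to be almost linear. This holds if the loss is the support function of a segment, up to a bounded error. We will show that it has this form when the $\Phi$-small and the $\Psi$-small continua cannot slide past each other, along some direction $w$, without meeting.

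This is false for general triples, since the two families may follow the same winding paths. However, given three frames we can choose a fourth one, the center of the tripod, at which each of the three pairs has a bounded horizontal loss. After a small adjustment, a $\Phi$-small arc coming from the left is joined at one point to a $\Psi$-small arc going to the right. Their union is our wall. Its translates force any path followed by both families to be almost straight. We take for $w$ the direction of the longest such path, or the vertical direction if all of them are short.

\subsection{Blocking.}\label{sec.block}

Fix a unit vector $w$. Let $t(z)=\ip zw$ and $s(z)=\ip z{w^\perp}$, and let
$$S_R(y)=\{z:|s(z)-s(y)|\leq R\}.$$

\begin{definition}
A compact set $Y$ \textit{blocks} the point $y$ in the direction $w$ at scale $R$ if no path in $S_R(y)\setminus Y$ joins $y$ to a point where $t>\max_Yt$. In particular $Y$ blocks its own points.
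\end{definition}

The next lemma allows us to exchange one point of a small continuum for any other.

\begin{lemma}\label{lem.exchange}
Let $Y$ be a $\Phi$-small continuum, let $y,z\in Y$ and $R\geq1$. There are $v\in\Z^2$ and $y'\in Y$ such that:
\begin{enumerate}
\item $y'$ and $z+v$ lie in $S_{2R+3}(y)$, and $t(z+v)\leq t(y')+2$;
\item $Y+v$ blocks $y$ in the direction $w$ at scale $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y'$ maximize $t$ on $Y\cap S_{2R+3}(y)$. If $z\in S_{2R+3}(y)$, take $v=0$. Otherwise we may suppose, by symmetry, that $s(z)>s(y)+2R+3$. Every open disc of radius $1$ meets $z+\Z^2$, so there is $v\in\Z^2$ with
$$s(y)+R<s(z+v)<s(y)+R+2,\qquad t(y')<t(z+v)<t(y')+2.$$
Then $s(v)<-R-1$, and $Y\cap(Y+v)=\emptyset$ by Lemma \ref{lem.hits}.

Suppose that $Y+v$ does not block $y$. Then there is a path $r_1\subset S_R(y)\setminus(Y+v)$ which starts at $y$ and ends with a ray of direction $w$. Let $r_2$ be the ray of direction $w$ from $z+v$. Let $l_1$ be the ray of direction $w^\perp$ from a maximum of $s$ on $Y$, and $l_2$ the ray of direction $-w^\perp$ from a minimum of $s$ on $Y+v$. Consider the connected sets
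$$P_1=r_1\cup Y\cup l_1,\qquad P_2=r_2\cup(Y+v)\cup l_2.$$

They are disjoint. Indeed, $r_2$ avoids $r_1$ because it lies outside $S_R(y)$, and it avoids $Y$ by the choice of $y'$. On $l_1$ the function $s$ is larger than anywhere on $P_2$. On $l_2$ it is smaller than anywhere on $P_1$, because $s(v)<-R$.

But around a large square the four rays come in the order $l_2,r_1,r_2,l_1$. This contradicts (T1).
\end{proof}

\subsection{Transversality bounds the defect.}\label{sec.trans}

For frames $\Phi,\Psi$, let $Q=[-\frac12,\frac12]^2$ and
$$\gamma=\Phi^{-1}(Q),\qquad\sigma=\Psi^{-1}(Q).$$

\begin{definition}\label{def.trans}
We say that $\Phi$ and $\Psi$ are \textit{$(R,L)$-transverse along $w$} if the following holds for both $w'=w$ and $w'=-w$. Let one of the sets $Y,Y'$ be a translate of $\gamma$ and the other a translate of $\sigma$. If $Y$ blocks a point $y\in Y'$ in the direction $w'$ at scale $R$, then there is $e\in\Z^2$, within distance $L$ of the ray $[0,\infty)w'$, such that
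$$Y\cap(Y'+e)\cap S_L(y)\neq\emptyset.$$
\end{definition}

\begin{proposition}\label{prop.trans}
If $\Phi$ and $\Psi$ are $(R,L)$-transverse along some $w$, with $R\geq1$, then $d(\Phi,\Id,\Psi)$ is bounded by a constant depending only on $R$ and $L$.
\end{proposition}
\begin{proof}
In this proof $O(1)$ is a quantity bounded in terms of $R$ and $L$. Let
$$M=\{m\in\Z^2:\gamma\cap(\sigma+m)\neq\emptyset\}.$$
The translates of $\gamma$ cover the plane, and so do those of $\sigma$. Hence, for unit vectors $u$, the numbers $h_{\Phi,\Id}(u)$, $h_{\Id,\Psi}(u)$, $h_{\Phi,\Psi}(u)$ differ by at most $2$ from $h_\gamma(u)$, $h_\sigma(-u)$, $h_M(u)$, respectively. Set
$$k(u)=h_\gamma(u)+h_\sigma(-u)-h_M(u).$$
It suffices to prove that
\begin{equation}\label{eq.loss}
k(u)=k(w)\ip uw+O(1)\qquad\text{if } |u|=1 \text{ and }\ip uw\geq0.
\end{equation}
Indeed, the same statement for $-w$ then gives $k(u)-k(-u)=(k(w)-k(-w))\ip uw+O(1)$ for all unit vectors $u$.

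Write $a\preceq b$ if $b-a$ is at distance $O(1)$ from $[0,\infty)w$. Let $u,u'$ be unit vectors with $\ip uw\geq0$ and $\ip{u'}w\geq0$. Then $a\preceq b$ implies $\ip ua\leq\ip ub+O(1)$, and similarly for $u'$.

Let $m$ maximize $\ip{u'}\cdot$ on $M$, and take $p\in\gamma\cap(\sigma+m)$. Let $z$ maximize $\ip u\cdot$ on $\gamma$, and let $y$ minimize $\ip u\cdot$ on $\sigma$. We make two exchanges.

Apply Lemma \ref{lem.exchange} to $\gamma$ and its points $p,z$. We get $v_1\in\Z^2$ and $p_1\in\gamma$ such that
$$z+v_1\preceq p_1,\qquad s(p_1)=s(p)+O(1),$$
and $\gamma+v_1$ blocks $p$ in the direction $w$. By transversality there are $m_1\succeq m$ and $p'\in(\gamma+v_1)\cap(\sigma+m_1)$ with $s(p')=s(p)+O(1)$.

Now apply Lemma \ref{lem.exchange}, in the direction $-w$, to $\sigma+m_1$ and its points $p',y+m_1$. We get $v_2\in\Z^2$ and $p_2\in\sigma+m_1$ such that
$$y+m_1+v_2\succeq p_2,\qquad s(p_2)=s(p)+O(1),$$
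and $\sigma+m_1+v_2$ blocks $p'$ in the direction $-w$. By transversality there is $e\preceq0$ such that $\gamma+v_1+e$ meets $\sigma+m_1+v_2$.

Thus $m_*=m_1+v_2-v_1-e$ belongs to $M$, and
$$m_*\succeq z-y-(p_1-p_2).$$
Moreover $p_1-p_2=\tau w+O(1)$ for some $\tau\in\R$. Taking the product with $u$, we find
\begin{equation}\label{eq.up}
k(u)\leq\tau\ip uw+O(1).
\end{equation}
On the other hand $p_1\in\gamma$, $p_2-m_1\in\sigma$ and $m_1\succeq m$. Therefore
\begin{equation}\label{eq.down}
k(u')\geq\ip{u'}{p_1-p_2+m_1-m}\geq\tau\ip{u'}w-O(1).
\end{equation}

If we take $u'=w$, then (\ref{eq.down}) gives $\tau\leq k(w)+O(1)$, and (\ref{eq.up}) gives the upper bound in (\ref{eq.loss}). If we take $u=w$, then (\ref{eq.up}) gives $\tau\geq k(w)-O(1)$, and (\ref{eq.down}) gives the lower bound for $k(u')$.
\end{proof}

\begin{corollary}\label{cor.thin}
For every $L_0>0$ there is $c(L_0)$ such that $d(\Phi,\Theta,\Psi)\leq c(L_0)$ whenever $\Delta(\Theta,\Psi)$ is $L_0$-thin.
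\end{corollary}
\begin{proof}
We may suppose that $\Theta=\Id$. Choose $w$ so that the oscillation of $s\circ\Psi-s$ is at most $L_0$. We check that $\Phi$ and $\Psi$ are $(L_0+3,L_0+3)$-transverse along $w$. Let $Y,Y',y,w'$ be as in Definition \ref{def.trans}.

Suppose that $Y'$ is a translate of $\sigma$. The path $\Psi^{-1}(\Psi(y)+\tau w')$, $\tau\geq0$, stays in $S_{L_0}(y)$ and tends to infinity in the direction $w'$. So it meets $Y$ for some $\tau$. The meeting point lies in $Y'+e$ for some $e\in\Z^2$ with $|e-\tau w'|\leq\sqrt2$.

Suppose now that $Y$ is a translate of $\sigma$. If $y\notin Y$, then $\Psi(y)$ is outside the unit square $\Psi(Y)$. It can then be joined to infinity in the direction $w'$ by a path in $S_2(\Psi(y))$ avoiding this square. The preimage of this path under $\Psi$ shows that $y$ is not blocked. Hence $y\in Y$, and we take $e=0$.
\end{proof}

By (\ref{eq.tetra}) it follows that
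\begin{equation}\label{eq.move}
d(\Phi,\Theta,\Psi)\leq d(\Phi,\Theta',\Psi)+2c(L_0)\qquad\text{if $\Delta(\Theta,\Theta')$ is $L_0$-thin.}
\end{equation}

\subsection{Choice of the middle frame.}\label{sec.middle}

We write $\varphi_i,\varphi,\psi,\theta,\theta'$ for the first coordinates of the frames $\Phi_i,\Phi,\Psi,\Theta,\Theta'$.

\begin{lemma}\label{lem.center}
Let $\Phi_1,\Phi_2,\Phi_3$ be frames, indexed modulo $3$. After possibly exchanging two of them, there is a frame $\Theta$ such that for each $i$,
$$\max(\theta-\varphi_i)+\max(\varphi_{i+1}-\theta)\leq\max(\varphi_{i+1}-\varphi_i)+2.$$
\end{lemma}
\begin{proof}
Let $D_{i,j}=\max(\varphi_j-\varphi_i)$. Order the frames so that $\sum_iD_{i,i+1}\geq\sum_iD_{i,i+2}$. The three intervals
$$[\,-D_{i,i+1},\ D_{i+1,i+2}-D_{i,i+2}\,]$$
are nonempty, by the triangle inequality. The sum of their left endpoints is at most $0$, and the sum of their right endpoints is at least $0$. So there are numbers $a_i$ such that $a_{i+1}-a_i$ lies in the $i$-th interval for each $i$. Set $b_{i+1}=D_{i,i+1}-a_i$. Then
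$$a_i+b_j\geq D_{i,j}\quad\text{for all }i,j,$$
with equality for $j=i+1$.

Apply Lemma \ref{lem.curve} with $c_i=-a_i$. The connected set $\{\varphi_j>b_j\}$ lies in $\bigcap_i\{\varphi_i>-a_i\}$ and contains a right half-plane. Thus
$$\{\varphi_j>b_j\}\subset\{\theta>0\}\subset\{\varphi_i>-a_i\}\quad\text{for all }i,j.$$
Translating by integers, we obtain $\theta-\varphi_i\leq a_i+1$ and $\varphi_j-\theta\leq b_j+1$. The lemma follows.
\end{proof}

\begin{definition}
The frames $\Phi,\Psi$ are \textit{joined} if $\Phi(0)=\Psi(0)=0$ and
$$\{\varphi<0\}\subset\{\pr_1<0\},\qquad\{\psi>0\}\subset\{\pr_1>0\}.$$
\end{definition}

The rest of the article proves the following.

\begin{proposition}\label{prop.joined}
There is $C'>0$ such that $d(\Phi,\Id,\Psi)\leq C'$ for all joined frames $\Phi,\Psi$.
\end{proposition}

\begin{proof}[Proof of Theorem D from Proposition \ref{prop.joined}]
By Lemma \ref{lem.center} and (\ref{eq.tetra}), it suffices to bound $d(\Phi,\Theta,\Psi)$ when
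$$\max(\theta-\varphi)+\max(\psi-\theta)\leq\max(\psi-\varphi)+2.$$
Let $p$ be a maximum of $\psi-\varphi$. Composing on the left with translations, we may suppose that the three frames vanish at $p$. The two maxima on the left-hand side are then nonnegative, so
$$\psi\leq\varphi,\qquad\theta\leq\varphi+2,\qquad\psi\leq\theta+2.$$

Apply Lemma \ref{lem.curve} to the sets $\{\varphi>0\}$ and $\{\theta>-2\}$, obtaining $W=\{\theta'>0\}$. The connected sets $\{\psi>0\}$ and $\{\theta>2\}$ are contained in $W$. Since $\{\theta>2\}\subset W\subset\{\theta>-2\}$, we have $|\theta-\theta'|\leq3$. So $\Delta(\Theta,\Theta')$ is $6$-thin.

The point $p$ is in the closure of $\{\psi>0\}$ and not in $W$. Hence $\theta'(p)=0$, and after a vertical translation $\Theta'(p)=0$. Also $\{\varphi<0\}$ is disjoint from $\overline W$. Therefore $\Phi\Theta'^{-1}$ and $\Psi\Theta'^{-1}$ are joined. By (\ref{eq.move}), $d(\Phi,\Theta,\Psi)\leq C'+2c(6)$.
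\end{proof}

\subsection{The walls.}\label{sec.walls}

From now on $\Phi$ and $\Psi$ are joined. We call a set \textbf{small} if it is $\Phi$-small or $\Psi$-small. Two sets are \textbf{of opposite types} if one is $\Phi$-small and the other is $\Psi$-small.

Let $z_-$ minimize $\pr_1$ on $\Phi^{-1}([-3,-1]\times[-1,1])$, and let $z_+$ maximize $\pr_1$ on $\Psi^{-1}([1,3]\times[-1,1])$. Define the arcs
$$\Gamma_-=\Phi^{-1}\big([0,\Phi(z_-)]\big),\qquad\Gamma_+=\Psi^{-1}\big([0,\Psi(z_+)]\big).$$
They start at $0$. Apart from this point, $\Gamma_-$ lies in $\{\pr_1<0\}$ and $\Gamma_+$ lies in $\{\pr_1>0\}$. The sets $\Phi(\Gamma_-)$ and $\Psi(\Gamma_+)$ have diameter at most $3$ for $|\cdot|_\infty$.

These arcs are long. Any compact $\Phi$-small set $Y$ has a translate $Y_1$ with $\Phi(Y_1)\subset[-3,-1)\times[-1,1]$. Then $Y_1+(1,0)\subset\{\pr_1<0\}$, so
\begin{equation}\label{eq.reach}
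\pr_1(z_-)<-\ext_1(Y)-1.
\end{equation}
In the same way, $\pr_1(z_+)>\ext_1(Y)+1$ for every compact $\Psi$-small set $Y$.

For a continuum $a$, let $V(a)$ be the set of points of $\Z^2$ which lie in the interior of a vertical segment with both endpoints in $a$.

\begin{lemma}\label{lem.sparse}
Let $a,Z$ be continua of opposite types with $\ext_1(a)\leq\ext_1(Z)+1$. Let $e\in\Z^2\setminus\{0\}$, and suppose that
$$a\subset U_e(Z)\setminus U_e(Z+e).$$
Then each line parallel to $e$ contains at most $15$ points of the form $v+ke$, $k\in\Z$, of $V(a)$, for any given $v\in\Z^2$.
\end{lemma}
\begin{proof}
We suppose that $a$ is $\Phi$-small and $Z$ is $\Psi$-small; the other case is symmetric. Let $S=S(Z,e)$. Since $S$ is convex, $V(a)\subset S$. For $v\in\Z^2\cap S$, let $A_v$ and $B_v$ be the components containing $v$ of $(\Gamma_-+v)\cap S$ and $(\Gamma_++v)\cap S$. They are initial subarcs of $\Gamma_-+v$ and $\Gamma_++v$.

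\textit{If $v\in V(a)$, then $a$ meets $A_v\cup B_v$.} Suppose not, and let $c=\pr_1(v)$. If $A_v$ is the whole arc $\Gamma_-+v$, then by (\ref{eq.reach}) it ends to the left of $a$, and we prolong it by a horizontal ray to the left. Otherwise we follow $\Gamma_-+v$ slightly beyond $A_v$, still avoiding $a$, up to a point outside $S$. From there we continue along a ray which goes to the left and avoids $S$. This ray is parallel to $e$ if $e$ is not vertical, and horizontal if it is. We prolong $B_v$ to the right in the same way, using $\ext_1(a)\leq\ext_1(Z)+1$.

We obtain a path from $\pr_1=-\infty$ to $\pr_1=+\infty$ which avoids $a$ and meets the column $\{\pr_1=c\}$ only at $v$. But $a$ has points on this column above and below $v$. Prolonging $a$ from these points by vertical rays, we contradict (T1).

Now we count the points of one class modulo $\Z e$. By Lemma \ref{lem.hits}, $a$ meets $A_v$ for at most $5$ of them.

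Suppose that $a$ meets $B_v$ and $B_{v+ke}=B_v+ke$, with $k\geq5$. Then $B_v$ has a point in $U_e(Z)$ and a point outside $U_e(Z+(1-k)e)$. By Lemma \ref{lem.nested}, for each $j$ with $3-k\leq j\leq-2$, the first point is in $U_e(Z+je)$ and the second is not. As $B_v$ is connected and lies in $S$, it meets $Z+je$ for all these $j$. Lemma \ref{lem.hits} gives $k-5\leq4$. So $a$ meets $B_v$ for at most $10$ points of the class.
\end{proof}

\begin{definition}
A \textit{parallel pair} of length $j-i$ consists of a $\Phi$-small continuum $a$ and a $\Psi$-small continuum $b$ such that $\pr_1(a)=\pr_1(b)=[i,j]$, with $i<j$ integers, and $a$ is disjoint from every vertical translate of $b$. We denote by $N$ the largest length of a parallel pair, with $N=0$ if there is none.
\end{definition}

The number $N$ is finite, since small sets have bounded diameter. By (T2) we have the following.

\begin{claim}\label{cl.N}
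Let $a,Z$ be continua of opposite types, with $a$ disjoint from every vertical translate of $Z$. Then $\pr_1(a)\cap\pr_1(Z)$ has length at most $N+2$.
\end{claim}

We now describe what happens when transversality fails. Fix the constants
$$R_1=1100,\qquad R=R_1+1,\qquad L=2R_1+3.$$

\begin{lemma}\label{lem.jump}
Suppose that $\Delta(\Phi,\Id)$ and $\Delta(\Id,\Psi)$ are not $(2R_1+2)$-thin, and that $\Phi,\Psi$ are not $(R,L)$-transverse along $w$. If $w$ is vertical let $\nu=\pr_1$, and if $w$ has slope $\lambda$ let $\nu=\nu_\lambda$. Then there are continua $a,Z$ of opposite types and $e\in\Z^2$ such that:
\begin{enumerate}
\item $e=(0,\pm1)$ if $w$ is vertical; otherwise $|\pr_1(e)|=1$ and $|\nu(e)|\leq1$;
\item $a\subset\conv(Z\cup(Z+e))$, and $a$ meets the segment $[z,z+e]$ for every $z\in Z$;
\item $\ext_\nu(Z)\geq R_1$;
\item $a\subset U_e(Z)\setminus U_e(Z+e)$;
\item $a$ is disjoint from every vertical translate of $Z$.
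\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y,Y',y,w'$ violate Definition \ref{def.trans}. The strip
$$E=\{|\nu-\nu(y)|\leq R_1+1\}$$
is contained in $S_R(y)$. The set $Y'$ is not $2R_1$-thin. So by (T2), the component $Z_0$ of $Y'\cap\{|\nu-\nu(y)|\leq R_1\}$ containing $y$ satisfies $\ext_\nu(Z_0)\geq R_1$.

For $j\geq0$ let $e_j=\pm(0,j)$ if $w$ is vertical, and $e_j=\pm(j,\lfloor\lambda j\rfloor)$ otherwise. The sign is chosen so that $e_j$ tends to infinity in the direction $w'$. These vectors are within distance $1$ of $[0,\infty)w'$, and $Z_0+e_j\subset E$. Since transversality fails, $Z_0+e_j$ is disjoint from $Y$.

Let $K_j=\conv((Z_0+e_j)\cup(Z_0+e_{j+1}))\subset E$. If for every $j$ the continua $Z_0+e_j$ and $Z_0+e_{j+1}$ were in the same component of $K_j\setminus Y$, then $Y$ would not block $y$. So $Y$ separates them in $K_j$ for some $j$. By (T3), a component $a$ of $Y\cap K_j$ separates them. Set $Z=Z_0+e_j$ and $e=e_{j+1}-e_j$. Items 1 to 3 hold.

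Let $z^*$ and $z_*$ be a maximum and a minimum of $\ip e\cdot$ on $Z$. The continuum $a$ lies in $S(Z,e)$ and avoids $Z$ and $Z+e$. It meets $(z^*,z^*+e)$, at a point from which the ray of direction $e$ avoids $Z$. It also meets $(z_*,z_*+e)$, at a point from which the ray of direction $-e$ avoids $Z+e$. This gives item 4.

For item 5, suppose first that $w$ is not vertical. If $a$ met $Z+(0,k)$, then $|k|\leq2R_1+2$, because $a$ and $Z$ lie in $E$. The vector $e_j+(0,k)$ would be within distance $L$ of $[0,\infty)w'$, contrary to the choice of $Y,Y',y,w'$.

Suppose now that $w$ is vertical. For the same reason, $a$ avoids $Z+ke$ for $k\geq-1$. For $k\leq-2$ we have $a\subset U_e(Z)\subset U_e(Z+ke)$ by Lemma \ref{lem.nested}, so $a$ avoids $Z+ke$ as well.
\end{proof}

\subsection{Case that all parallel pairs are short.}\label{sec.short}

Suppose that $N\leq20$. If $\Delta(\Phi,\Id)$ or $\Delta(\Id,\Psi)$ is $(2R_1+2)$-thin, then Corollary \ref{cor.thin} bounds the defect.

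Otherwise $\Phi$ and $\Psi$ are $(R,L)$-transverse along $(0,1)$. Indeed, if they were not, Lemma \ref{lem.jump} would give continua $a,Z$ with $\pr_1(a)=\pr_1(Z)$ of length at least $R_1$, and satisfying item 5. This contradicts Claim \ref{cl.N}. By Proposition \ref{prop.trans}, Proposition \ref{prop.joined} holds in this case.

\subsection{Case that there is a long parallel pair.}\label{sec.long}

Suppose that $N\geq21$. Fix a parallel pair $(a_0,b_0)$ of length $N$, with $\pr_1(a_0)=[i,j]$.

\subsubsection{Straightening between the columns.}

Project to the closed annulus $[i,i+1]\times\T^1$. The image of $b_0$ contains a continuum which joins the two boundary circles and avoids the image of $a_0$. So there is a simple polygonal arc crossing the annulus and avoiding the image of $a_0$. Let $\delta\subset[i,i+1]\times\R$ be a lift of this arc.

By (T5) there is $g\in\cH$ which fixes every column pointwise and maps $\delta$ to a straight segment. The set $\Delta(\Id,g)$ is $2$-thin, so by (\ref{eq.move}) it suffices to bound
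$$d(\Phi,g,\Psi)=d(\Phi g^{-1},\Id,\Psi g^{-1}).$$
The frames $\Phi g^{-1},\Psi g^{-1}$ are joined, and their parallel pairs are the images under $g$ of those of $\Phi,\Psi$. We may therefore assume that \textit{$\delta$ is a straight segment}. Let $\mu$ be its slope.

Let $a_1$ be a subcontinuum of $a_0$ with $\pr_1(a_1)=[i,i+1]$. It meets no vertical translate of $\delta$, so $\ext_{\nu_\mu}(a_1)\leq1$ by Lemma \ref{lem.band}. A $\Phi$-small continuum meets at most three translates of $a_1$ over a given interval $[c,c+1]$. Using Lemma \ref{lem.band} again,
\begin{equation}\label{eq.unit}
\ext_{\nu_\mu}(Y)\leq5\quad\text{for each $\Phi$-small continuum $Y$ between two consecutive columns.}
\end{equation}

\subsubsection{The longest pair is almost straight.}

\begin{claim}\label{cl.straight}
There is $\lambda\in\R$ such that $\ext_{\nu_\lambda}(a_0)\leq520$.
\end{claim}
\begin{proof}
Let $e=(0,1)$. For each $k$, the continuum $a_0$ is either contained in $U_e(b_0+ke)$ or disjoint from it. The former holds for very negative $k$, and the latter for very positive $k$. So Lemma \ref{lem.sparse} applies to $a_0$ and some $Z=b_0+ke$. It shows that $a_0$ meets each column in a set of diameter at most $16$.

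For each integer $c\in[i,j]$ choose a point $(c,f(c))\in a_0$. We claim that
\begin{equation}\label{eq.quasi}
|f(c+m)-f(c)-f(c'+m)+f(c')|\leq68
\end{equation}
whenever $m\geq1$ and the four arguments lie in $[i,j]$.

Take subcontinua $a',a''$ of $a_0$ which project onto $[c,c+m]$ and $[c',c'+m]$. Suppose that (\ref{eq.quasi}) fails. Then there are four integers $k$ between $f(c)-f(c')$ and $f(c+m)-f(c'+m)$, at distance more than $32$ from both. For each of them, $a''+(c-c',k)$ is below $a'$ on one of the columns $c$, $c+m$, and above $a'$ on the other. So it meets $a'$ by (T1). This contradicts Lemma \ref{lem.hits}.

Let $\lambda$ be the slope of the affine function which agrees with $f$ at $i$ and $j$, and let $f_0$ be $f$ minus this function. Let $|f_0|$ be maximal at $c$. If $c-i\leq j-c$, then (\ref{eq.quasi}) gives $|f_0(2c-i)-2f_0(c)|\leq68$, and hence $|f_0(c)|\leq68$. The other case is symmetric. So the points of $a_0$ on the columns are within vertical distance $84$ of a line of slope $\lambda$.

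The continuum $a_1$ has points on two consecutive columns, so $|\lambda-\mu|\leq169$. By (T2), each point of $a_0$ is joined to a column by a subcontinuum of $a_0$ lying between two consecutive columns. By (\ref{eq.unit}), it is then within vertical distance $84+5+169=258$ of the line.
\end{proof}

Set $\nu=\nu_\lambda$. By Lemma \ref{lem.band}, $\ext_\nu(b_0)\leq521$.

Let $Y$ be a small continuum with $\ext_1(Y)\leq N-1$. Then $\pr_1(Y)$ lies in an integer translate of $[i,j]$. Over this interval, $Y$ meets at most three translates of $a_0$ if it is $\Phi$-small, and at most three translates of $b_0$ if it is $\Psi$-small. Lemma \ref{lem.band} gives:
\begin{equation}\label{eq.flat}
\text{if $Y$ is a small continuum and }\ext_1(Y)\leq N-1,\text{ then }\ext_\nu(Y)\leq525.
\end{equation}

\subsubsection{Transversality along the longest pair.}

As in Section \ref{sec.short}, we may suppose that $\Delta(\Phi,\Id)$ and $\Delta(\Id,\Psi)$ are not $(2R_1+2)$-thin. Let $w$ be a unit vector of slope $\lambda$.

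\begin{claim}
The frames $\Phi$ and $\Psi$ are $(R,L)$-transverse along $w$.
\end{claim}
\begin{proof}
Suppose not, and let $a,Z,e$ be given by Lemma \ref{lem.jump}. By items 1 to 3,
$$\ext_1(a)\leq\ext_1(Z)+1,\qquad\ext_\nu(a)\geq R_1-1,$$
and $\pr_1(a)\cap\pr_1(Z)$ has length at least $\ext_1(a)-1$. By item 5 and Claim \ref{cl.N},
$$\ext_1(a)\leq N+3.$$

Let $a^+$ be a component of $a\cap\{\nu\geq\max_a\nu-526\}$ which contains a maximum of $\nu$ on $a$. Let $a^-$ be a component of $a\cap\{\nu\leq\min_a\nu+526\}$ which contains a minimum. By (T2), $\ext_\nu(a^\pm)=526$, and so $\ext_1(a^\pm)>N-1$ by (\ref{eq.flat}).

Both intervals $\pr_1(a^\pm)$ lie in $\pr_1(a)$. Hence their intersection has length greater than $N-5\geq16$, and $a^+$ and $a^-$ both meet $16$ consecutive columns. On these columns, $V(a)$ contains every integer point where $\nu$ belongs to the interval
$$\big(\min_a\nu+526,\ \max_a\nu-526\big),$$
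whose length is at least $R_1-1-1052=47$.

Recall that $|\pr_1(e)|=1$ and $|\nu(e)|\leq1$. On the appropriate extreme column, choose $v\in\Z^2$ with $\nu(v)$ within distance $1$ of the midpoint of this interval. Then the $16$ points $v,v+e,\dots,v+15e$ belong to $V(a)$. By item 4 of Lemma \ref{lem.jump}, this contradicts Lemma \ref{lem.sparse}.
\end{proof}

By Proposition \ref{prop.trans}, the defect is bounded by an absolute constant in this case too. This completes the proof of Proposition \ref{prop.joined}, and with it the proof of Theorem D. \qed

\end{document}
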